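\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\M{\mathbf M}
\def\H{\mathcal H}
\def\N{\mathcal N}
\def\e{\epsilon}
\def\bs{\setminus}
\def\res{\mathbin{\llcorner}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{pro}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\begin{document}

\begin{center}\Large\textbf{On area-minimizing cones that admit no calibration}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip
\centerline{\large\textbf{Abstract.}}
An area-minimizing cone of codimension one, or of dimension at most two, always has a calibration, possibly discontinuous. We show that this fails in every dimension $m\ge3$: there are three oriented 3-planes in $\R^7$ whose sum is area-minimizing, while twice their sum is not. So an area-minimizing integral current need not be calibrated, even by a measurable form, in any neighborhood of a singular point. For each $Q\ge1$ we also construct a 4-dimensional cone with smooth connected link whose $k$-th multiple is area-minimizing exactly when $k\le Q$. Minimality is proved by adapting the stopping time argument that X.~Liang introduced for almost orthogonal unions of planes.

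\section{Introduction and preliminaries}

\subsection{Introduction}

This article answers the following question: \emph{is every area-minimizing cone calibrated?}

A calibration is a closed form of comass one, and a current is calibrated when the form takes the value one on its tangent planes \cite{HL}. This is the standard way to prove that an oriented surface minimizes area. It also proves that all multiples of the surface are minimizing. Federer \cite{Fe74} showed that this stronger property characterizes calibrated currents, once flat cochains (bounded, measurable, weakly closed forms) are accepted as calibrations.

Globally the two properties differ. Young \cite{Yo}, Morgan \cite{Mo84b} and White \cite{Wh} found curves in $\R^4$ for which a multiple can be spanned more efficiently than the curve itself. On closed oriented manifolds, in codimension at least two, Liu \cite{Liu} found open sets of metrics in which the minimizers of a given homology class have no measurable calibration. These results do not decide the local question. Near a regular point every minimizer is calibrated. At a singular point the first case to examine is that of a cone, for which the local and global questions coincide.

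\medskip

For cones the known results point to a positive answer. Minimizing cones of codimension one are calibrated \cite{Fe74}. Those of dimension two are sums of complex lines \cite{Mo82}. Every minimizing pair of oriented planes is calibrated, by the angle criterion of Lawlor \cite{La89} and Nance \cite{Na}, and so is every oriented cone that satisfies Lawlor's curvature criterion \cite{La91}. The closest negative result is due to Zhang \cite{Zh25,Zh26}, who exhibited minimizing cones of high codimension with no \emph{smooth} calibration. His examples do have calibrations which are singular only at the vertex. To our knowledge, no minimizing cone without any calibration was known.

Our first example has the lowest possible dimension. Write the points of $\R^7=\R\times\C^3$ as $(s,z,w,y)$, set $a=a_1+ia_2=(z+w)/\sqrt2$, and for $t\in\R$ let
$$P^1=\{w=y=0\},\qquad P^2=\{z=y=0\},\qquad P^3_t=\{z=w,\ a_2+is=t\bar y\}.$$
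We orient these 3-planes by the coordinates $(s,z)$, $(s,w)$ and $(a_1,y)$.

\begin{thm}[Three planes]\label{main}
There exists $t_0>0$ such that $C_t=P^1+P^2+P^3_t$ is area-minimizing for $|t|<t_0$. For $t\ne0$ the cone $2C_t$ is not area-minimizing, and so $C_t$ is not calibrated.
\end{thm}

This cone is reducible and singular along a line. The second theorem shows that neither feature is needed, and that calibrability cannot be tested on a fixed number of multiples.

\begin{thm}[Smooth connected links]\label{second}
For every integer $Q\ge1$ there is a 4-dimensional cone $C$ in some Euclidean space, over a smooth compact connected oriented submanifold of the unit sphere, such that for integers $k\ge1$ the cone $kC$ is area-minimizing if and only if $k\le Q$.
\end{thm}

Minimality has to be proved here without a calibration. Liang \cite{Li1,Li2} met the same difficulty for almost orthogonal unions of planes, in the setting of minimal sets, and we follow her plan. Suppose that cones arbitrarily near a well understood one are not minimizing. Take minimizing competitors, and stop at the first radius $r$ where they move away from the cone. Inside the critical ball they can save only $o(r^m)$ of area. In her setting the departure from the cone costs a fixed multiple of $r^m$ outside the ball, which is a contradiction.

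Our additional observation is that this cost depends on the number of sheets. The departures that cost nothing turn out to be holomorphic, and a multiple of the cone has more of them than the cone itself. For three planes they are the conics $zw=c$, which we show to be harmless. When $P^1$ is doubled, the cubic $zw^2=3w-2$ becomes available too, and it touches $P^3_t$ at a forbidden angle.

Other ingredients also have antecedents. Minimizers that approach a calibrated cone fast enough are shown to be calibrated in \cite{EFM,Lee}; here the decay has to be derived. The deformation used for Theorem \ref{second} is Calabi's \cite{Ca}, from which Arezzo and Micallef \cite{AM} obtained stable non-holomorphic minimal surfaces. Stability of finite covers is studied by Fraser and Schoen \cite{FS}, and holomorphic Jacobi fields of critical decay on cones by Dimler and Lee \cite{DL}.

\medskip

Section 2 contains pointwise estimates and a splitting lemma.

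Section 3 sets up the stopping time, which serves for both theorems.

Sections 4 and 5 prove that $C_t$ is minimizing, and Section 6 that $2C_t$ is not.

Section 7 proves a perturbation theorem for complex cones, and Section 8 deduces Theorem \ref{second}.

Section 9 gives a corollary and two questions.

\subsection{Preliminaries}

$B_r$ is the open ball of radius $r$ about the origin, and $B=B_1$;

$\M(T)$, $\|T\|$ and $\vec T$ are the mass, mass measure and orientation of a current $T$;

a \emph{cycle} is a locally integral current in $\R^n$ without boundary, and a \emph{cone} is a cycle invariant under dilations;

$D_\alpha(T,A)=\int_A(1-\alpha(\vec T))\,d\|T\|$ for a form $\alpha$ of comass one, and $D_\alpha(T)=D_\alpha(T,\R^n)$;

in estimates, $K$ and $c$ are positive constants that may change from line to line.

\begin{defn}
A cone $C$ is \emph{(area-)minimizing} if $\M(C\res B)\le\M(S)$ for every compactly supported integral current $S$ with $\partial S=\partial(C\res B)$. It is \emph{calibrated} if, for some $r>0$, there is a closed flat cochain $\alpha$ near $\overline B_r$ such that $\alpha(S)\le\M(S)$ for all $S$, with equality for $S=C\res B_r$.
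\end{defn}

If $C$ is calibrated then every $kC$ is minimizing. Indeed a competitor $S$ for $kC\res B_r$ can be projected into $\overline B_r$, and then $k\M(C\res B_r)=\alpha(S)\le\M(S)$.

We use freely the basic theory of currents \cite{Fe69,Si}. In particular, $T$ is minimizing if and only if $\R\times T$ is. If $T'+T''$ is minimizing and $\|T'+T''\|=\|T'\|+\|T''\|$, then $T'$ is minimizing. A cycle whose tangent planes almost all contain a fixed vector is a cylinder in that direction. We also need three theorems.

\begin{thm}[Allard \cite{Al}]\label{allard}
If minimizing currents without boundary in an open set converge there to a smooth submanifold with multiplicity one, the convergence is locally smooth.
\end{thm}

\begin{thm}[King \cite{Ki}]\label{king}
A cycle in $\C^N$ whose tangent planes are almost all complex and positively oriented is a locally finite sum of complex subvarieties with positive integer multiplicities.
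\end{thm}

\begin{thm}[Morgan \cite{Mo82}]\label{morgan}
A 2-dimensional cone is minimizing if and only if it is a sum of planes which are positively oriented complex lines for one orthogonal complex structure on their span.
\end{thm}

\section{Estimates for unit simple vectors}

Let $\omega_z,\omega_w,\omega_y$ be the area forms of the three complex factors of $\R^7$, let $e=\partial/\partial a_1$, and set
$$\phi_1=ds\wedge(\omega_z+\omega_w),\qquad\phi_2=da_1\wedge\omega_y,\qquad\phi=\phi_1+\phi_2.$$
The form $\phi_1$ calibrates exactly the products of the $s$-axis with the complex lines of the $(z,w)$-plane, and $\phi_2$ calibrates only $P^3_0$.

\begin{lem}\label{comass}
The form $\phi$ has comass one and calibrates $C_0$. If $\xi$ is a unit simple 3-vector with $\phi(\xi)=1$, then either $dy$ has rank two on $\xi$ and $\xi$ contains $e$, or $dy$ has smaller rank and $\phi_1(\xi)=1$, $\phi_2(\xi)=0$.
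\end{lem}

\begin{proof}
We argue as in \cite[Lemma 2.1]{DHM}. Diagonalizing $|dy|^2$ on $\xi$ gives an orthonormal basis $f_j=u_j+v_j$ of $\xi$, where the $u_j$ are mutually orthogonal vectors of the $y$-plane, $u_3=0$, and the $v_j$ lie in $\{y=0\}$. Then
$$\phi_2(\xi)+\phi_1(\xi)\le|u_1||u_2||da_1(f_3)|+|v_1||v_2|\le1.$$
If $|u_1||u_2|>0$, equality forces $f_3=\pm e$. Otherwise $\phi_2(\xi)=0$.
\end{proof}

\begin{lem}\label{wirt}
Let $\alpha$ be $\phi_1$, $\phi_2$, or $\omega^2/2$, where $\omega$ is the K\"ahler form of $\C^N$. Every unit simple vector $\xi$ is within $K\sqrt{1-\alpha(\xi)}$ of one calibrated by $\alpha$.
\end{lem}

\begin{proof}
We may assume $\alpha(\xi)>0$. It is enough to come this close to a nonnegative multiple of a calibrated vector.

For $\omega^2/2$, take a positive orthonormal basis of $\xi$ in which $\omega|_\xi=c_1f_1^*\wedge f_2^*+c_2f_3^*\wedge f_4^*$ with $c_j\in(0,1]$. Then $\alpha(\xi)=c_1c_2$, $|f_2-if_1|^2=2(1-c_1)$ and $|f_4-if_3|^2=2(1-c_2)$. So $f_1\wedge if_1\wedge f_3\wedge if_3$ works.

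For $\phi_1$, set $J(s,z,w,y)=(0,iz,iw,0)$, and take a positive orthonormal basis with $ds(f_0)>0$ and $ds(f_1)=ds(f_2)=0$. Then $\phi_1(\xi)=ds(f_0)\langle Jf_1,f_2\rangle$. Hence $|f_0-\partial_s|^2$, $|f_2-Jf_1|^2$ and $|f_1+Jf_2|^2$ are at most $2(1-\phi_1(\xi))$, and $\partial_s\wedge(-J^2f_1)\wedge Jf_1$ works. The case of $\phi_2$ is the same.
\end{proof}

The next lemma says that nothing is gained by joining two almost orthogonal 3-dimensional sheets. It is in the spirit of Lawlor's vanishing calibrations \cite{La91}. We give a direct proof, which applies whether or not the sheets meet.

\begin{lem}\label{split}
Let $\Pi_1,\Pi_2$ be orthogonal oriented 3-dimensional subspaces of $\R^7$. Let $\gamma_j\subset\partial B$ be a sphere close enough in $C^6$ to $\Pi_j\cap\partial B$. Then $\gamma_j$ bounds a disc $\Sigma_j$, and $\M(T)\ge\M(\Sigma_1)+\M(\Sigma_2)$ for every integral current $T$ in $\overline B$ with $\partial T=\gamma_1+\gamma_2$.
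\end{lem}

\begin{proof}
By the implicit function theorem $\gamma_j$ bounds a minimal disc $\Sigma_j$, which is the part in $\overline B$ of the graph of a map $u_j:\Pi_j\to\Pi_j^\perp$ with $\|u_j\|_{C^5}\le\e$. Here $\e$ is as small as we wish. Let $\pi_j,\pi_j^\perp$ be the orthogonal projections, and set
$$N_j=\pi_j^\perp-u_j\circ\pi_j,\qquad X_1=\pi_1\circ N_2,\qquad X_2=\pi_2\circ N_1.$$
Each pair $(X,N)=(X_j,N_j)$ is a coordinate system close to the standard one. At the point $(X,N)$, let $\xi$ be the simple vector with $dX^{123}(\xi)=1$ on which $dN=p\,dX$. Its norm $L(X,N,p)$ is, for $|p|\le1$, within $K\e$ of $\det(I+p^Tp)^{1/2}$ in $C^4$. Define the closed form
$$\theta_j=L(X,0,0)\,dX^{123}+d\Big(\sum_kN\cdot L_{p_k}(X,0,0)\,\iota_kdX^{123}\Big)-\tau\,d\big(|N|^2X^1dX^{23}\big),$$
where $\iota_k$ is contraction with $\partial/\partial X^k$ and $\tau>0$ is small.

The Euler--Lagrange expression $\sum_k\partial_kL_{p_k}(X,0,0)-L_N(X,0,0)$ vanishes when $(X,0)\in\Sigma_j$. At a point of $\overline B$ it is at most $K\e|N|$ in norm, since $(X,0)$ is within $K|N|$ of $\Sigma_j$. So the first two terms of $\theta_j(\xi)$ give the first order Taylor polynomial of $L$ in $(N,p)$, up to $K\e|N|^2$. For $|p|\le p_0$ small,
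$$|\xi|-\theta_j(\xi)\ge(\tfrac14-K\e-K\tau)|p|^2+(\tfrac\tau2-K\e)|N|^2.$$
Every term of the other form $\theta_{3-j}$ contains two factors $dX_{3-j}$, and $X_{3-j}$ is a component of $N_j$. Hence $|\theta_{3-j}(\xi)|\le K(p_0+\e+\tau)|p|^2$. If we choose $p_0$, then $\tau$, then $\e$ small, we get $(\theta_1+\theta_2)(\xi)\le|\xi|$ for $|p|\le p_0$, with equality along $\Sigma_1$ and $\Sigma_2$.

For the remaining planes, note that $\theta_1+\theta_2$ is within $K(\e+\tau)$ of the sum of the volume forms of $\Pi_1$ and $\Pi_2$. On a unit $\xi$ this sum is at most $\prod\cos\beta_k+\prod\sin\beta_k$, where $\beta_1,\beta_2,\beta_3$ are the angles between $\xi$ and $\Pi_1$. So it is less than one unless $\xi$ is $\Pi_1$ or $\Pi_2$ (cf.\ \cite[Lemma 5.2]{Mo84a}). Thus for small $\tau$ and $\e$ the form $\theta_1+\theta_2$ calibrates $\Sigma_1+\Sigma_2$ in $\overline B$.
\end{proof}

\section{Minimizing competitors and a stopping time}\label{stop}

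Let $C_\nu$ be $m$-dimensional cones of bounded density, which converge to a cone $C$ as currents and as sets. Let $g_\nu$ be scalar products that tend to the Euclidean one. Suppose that $C_\nu$ is not minimizing for $g_\nu$.

Replace $C_\nu\res B$ by a $g_\nu$-minimizing integral current with the same boundary, and call the resulting cycle $T_\nu$. By the convex hull property $T_\nu=C_\nu$ outside $\overline B$, and by monotonicity
\begin{equation}\label{mass}
\|T_\nu\|(B_r)\le Kr^m\quad\text{for all }r>0.
\end{equation}
Set $\delta(x)=\dist(x,\spt C)/|x|$. For a fixed small $\e>0$, the \emph{critical radius} is
$$r_\nu=\sup\{|x|:x\in\spt T_\nu\bs\{0\},\ \delta(x)\ge\e\},$$
with $\sup\emptyset=0$. For large $\nu$ we have $r_\nu\le1$. If $r_\nu>0$, let $S_\nu$ be the dilation of $T_\nu$ by $1/r_\nu$.

\begin{lem}\label{limit}
Suppose that $r_\nu>0$, and that $D_\alpha(S_\nu,B_R)\to0$ for all $R$, where $\alpha$ is a constant form of comass one. Then along a subsequence $S_\nu\to S$ and $\|S_\nu\|\to\|S\|$, where $S$ is a cycle calibrated by $\alpha$. Moreover $\delta\le\e$ on $\spt S\bs\overline B$, and $\spt S\not\subset\spt C$.
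\end{lem}

\begin{proof}
By \eqref{mass} we may assume that $S_\nu\to S$ and $\|S_\nu\|\to\mu$. Then $\|S\|\le\mu=\alpha(\vec S)\|S\|\le\|S\|$, which gives the first assertion. The bound on $\delta$ passes to the limit. Finally $\spt S_\nu$ contains a unit vector $x_\nu$ with $\delta(x_\nu)\ge\e$, and $S_\nu$ is $g_\nu$-minimizing in the ball of radius $\e/2$ about $x_\nu$. By monotonicity it has mass at least $c\e^m$ there, so $\|S\|$ charges the complement of $\spt C$.
\end{proof}

\section{Estimates outside the critical ball}

We now begin the proof of Theorem \ref{main}. Suppose that $C_{t_\nu}$ is not minimizing for a sequence $t_\nu\to0$. Apply Section \ref{stop} with $C=C_0$, the Euclidean metric, and $\e=1/100$. The open cones
$$U'=\{\dist(x,P^1\cup P^2)<2\e|x|\},\qquad U''=\{\dist(x,P^3_0)<2\e|x|\}$$
have closures that meet only at $0$, and they cover $\spt T_\nu\bs\overline B_{r_\nu}$. Choose rotations $R_\nu\to I$ with $R_\nu P^3_0=P^3_{t_\nu}$, and set $\widetilde S_\nu=(R_\nu^{-1})_\#S_\nu$.

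\begin{lem}\label{energy}
For large $\nu$ we have $r_\nu>0$. Moreover $D_\phi(S_\nu,B_R)\to0$ for every $R$, and
\begin{equation}\label{finite}
D_{\phi_1}(S_\nu,U'\bs\overline B_2)+D_{\phi_2}(\widetilde S_\nu,U''\bs\overline B_2)\le K.
\end{equation}
\end{lem}

\begin{proof}
Let $r\in[r_\nu,1]$, $r>0$. Choose $\rho\in(r,2r)$ such that $T^0=T_\nu\res B_\rho$ has boundary mass at most $Kr^2$. Let $T',T''$ be the parts of $T_\nu-T^0$ in $U'$ and $U''$. Taking cones over their boundaries, we get currents $Z',Z''$ of mass at most $Kr^3$ such that $T'+Z'$ and $T''+Z''$ are cycles. Outside $B_2$ these cycles agree with $P^1+P^2$ and $P^3_{t_\nu}$. Also $T^0-Z'-Z''$ is a compactly supported cycle.

Let $\alpha',\alpha''$ be constant calibrations of $P^1+P^2$ and of $P^3_{t_\nu}$. With all currents restricted to $B_3$,
\begin{align*}
\M(C_{t_\nu})&=(T'+Z')(\alpha')+(T''+Z'')(\alpha'')\\
&=(T^0+T')(\alpha')+T''(\alpha'')+Z''(\alpha''-\alpha').
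\end{align*}
So, if $\gamma_\nu>0$ is the area saved by $T_\nu$,
\begin{equation}\label{gain}
\gamma_\nu+D_{\alpha'}(T^0+T')+D_{\alpha''}(T'')\le K|\alpha''-\alpha'|\,r^3.
\end{equation}
If $r_\nu=0$, letting $r\to0$ gives a contradiction. Now take $r=r_\nu$. The choice $\alpha'=\phi$, $\alpha''=(R_\nu^{-1})^*\phi$ gives the second assertion. The choice $\alpha'=\phi_1$, $\alpha''=(R_\nu^{-1})^*\phi_2$ gives \eqref{finite}.
\end{proof}

Let $S$ be the limit given by Lemma \ref{limit}. It is also the limit of $\widetilde S_\nu$, and it satisfies both bounds in \eqref{finite}. We next show that the ends of $S$ remember the boundary values of $T_\nu$. The reason is that balls have positive capacity in dimension three.

Let $P$ be $P^1$, $P^2$ or $P^3_0$, with its coordinates $(\sigma,u)=(s,z)$, $(s,w)$ or $(a_1,y)$. Let $\alpha=\phi_1$ in the first two cases and $\alpha=\phi_2$ in the third. Set
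$$W=\{|\sigma|<|u|,\ |u|>2,\ \dist(x,P)<|u|/10\}.$$
In $W$ the supports of our cycles satisfy $\dist(x,P)\le|u|/20$. Fix a smooth $\eta\ge0$ with integral one, supported in $(-1,1)\times(3,4)$, and let $\eta_l=4^{-l}\eta(2^{-l}\,\cdot)$. For a function $v$ on $W$ define the mean value
$$\mu_l(T,v)=(T\res W)\Big(v\,\eta_l(\sigma,|u|)\,d\sigma\wedge d|u|\wedge\frac{du}{2\pi iu}\Big).$$

\begin{lem}\label{capacity}
Let $v$ be smooth on $W$, with bounded differential, and equal to a constant $v_0$ on $P$. Suppose that $dv\wedge du$ vanishes on every plane calibrated by $\alpha$. Then $\mu_l(S,v)\to v_0$ as $l\to\infty$.
\end{lem}

\begin{proof}
Let $T=S_\nu$, or $T=\widetilde S_\nu$ in the third case. Write $(\eta_{l+1}-\eta_l)\,d\sigma\wedge d\rho=d\kappa_l$, where $\kappa_0$ has compact support in the convex set $\{|\sigma|<\rho,\ \rho>2\}$ and $\kappa_l$ is its pull-back by the dilation $2^{-l}$. Then $|\kappa_l|\le K2^{-l}$. By Stokes' theorem, Lemma \ref{wirt}, \eqref{mass} and \eqref{finite},
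\begin{align*}
|\mu_{l+1}(T,v)-\mu_l(T,v)|&=\Big|(T\res W)\Big(dv\wedge\kappa_l\wedge\frac{du}{2\pi u}\Big)\Big|\\
&\le K4^{-l}\int_{W\cap B_{K2^l}}\sqrt{1-\alpha(\vec T)}\,d\|T\|\le K2^{-l/2}.
\end{align*}
For fixed $\nu$ and large $l$ we have $\mu_l(T,v)=v_0$. Summing, $|\mu_l(T,v)-v_0|\le K2^{-l/2}$ for all $l\ge0$, uniformly in $\nu$. Let $\nu\to\infty$.
\end{proof}

\section{Classification of the limit and minimality of $C_t$}

\begin{pro}\label{class}
We have $S=\R\times\{zw=c,\ y=0\}+P^3_0$ for some $c\in\C\bs\{0\}$.
\end{pro}

\begin{proof}
Write $S=S^1+S^2$, where $S^2$ is the part on whose tangent planes $dy$ has rank two. By Lemma \ref{comass}, $\phi_1=1$ and $\phi_2=0$ on $S^1$, and the tangent planes of $S^2$ contain $e$.

\textbf{The part $S^2$.} Almost every slice of $S$ by the map $y$ is a 1-cycle tangent to $e$, hence invariant under translations along $e$. By the coarea formula these slices determine $S^2$, so $S^2$ is invariant too. The set $U''\bs\overline B_2$ contains infinitely many disjoint translates along $e$ of any ball. Therefore \eqref{finite} gives $D_{\phi_2}(S^2)=0$. It also shows that $S^1$ has finite mass in $U''$.

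So the translates of $S$ by $-le$ converge to $S^2$ as $l\to\infty$, and $S^2$ is a cycle. Its tangent planes all equal $P^3_0$, so it is a sum of translates of $P^3_0$ with positive integer multiplicities. Apply Lemma \ref{capacity} with $P=P^3_0$. The form that defines $\mu_l$ is a multiple of $\phi_2$, so $S^1$ does not contribute. With $v=1$ we see that there is exactly one translate, of multiplicity one. With the linear functions $v$ that vanish on $P^3_0$ we get $S^2=P^3_0$.

\textbf{The part $S^1$.} Now $S^1$ is a cycle calibrated by $\phi_1$. By Theorem \ref{king}, $S^1=\R\times\Gamma$, where $\Gamma$ is a sum of complex curves in $\C^3$, on each of which $y$ is constant. If $Z\in\spt\Gamma$ and $|Z|>1$, the line $\R\times\{Z\}$ lies in $U'\cup U''$, hence in $U'$. So outside a compact set $\Gamma$ consists of two finite branched coverings, one of $\{|z|>2\}$ and one of $\{|w|>2\}$, in thin cones about the two axes.

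Apply Lemma \ref{capacity} with $P=P^1$. The choice $v=1$ shows that the first covering has degree one. It is thus the graph of a holomorphic function $w(z)=O(|z|)$ and a constant $y$. For $v=y$, $w$ and $w/z$, the number $\mu_l(S,v)$ is the constant Laurent coefficient of $v$ on this graph, so these three coefficients vanish. Hence $y=0$ and $zw$ is bounded on this end. The same holds on the other end.

The normalization of $\Gamma$ becomes compact when two points are added. Each component contains an end, since $\C^3$ has no compact curves. So on each component $y=0$ and $zw$ is constant. As there is exactly one end along each axis, $\Gamma=\{zw=c,\ y=0\}$. Finally $c\ne0$, because $\spt S\not\subset\spt C_0$.
\end{proof}

We can now reach a contradiction. Since $S_\nu=C_{t_\nu}$ outside $\overline B_{1/r_\nu}$ and $c\ne0$, we have $r_\nu\to0$. So on each fixed ball $S_\nu$ is eventually minimizing, and its support converges to that of $S$.

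The cylinder $S^1$ is smooth. It is disjoint from $P^3_0$ unless $c$ is a positive real number. In that case they meet at the two points $\pm(0,\sqrt c,\sqrt c,0)$, where the tangent plane $\{z=-w,\ y=0\}$ of the cylinder is orthogonal to $P^3_0$. Let $\mathcal B$ be the union of two small balls about these points, or the empty set if there are none.

For large $\nu$ the part of $S_\nu$ outside $\mathcal B$ splits into two currents with disjoint supports. In a large fixed ball one is near $S^1$ and the other near $P^3_0$, and beyond that ball one lies in $U'$ and the other in $U''$. By Theorem \ref{allard}, if the two balls are small enough and $\nu$ is large, Lemma \ref{split} applies in each of them after rescaling. Replace $S_\nu\res\mathcal B$ by the discs of that lemma.

We obtain two cycles, which agree outside a compact set with $P^1+P^2$ and with $P^3_{t_\nu}$. In a large ball the sum of their masses is at most the mass of $S_\nu$. But $P^1+P^2$ and $P^3_{t_\nu}$ are each minimizing, so $S_\nu$ saves no area. This contradicts $\gamma_\nu>0$, and proves that $C_t$ is minimizing for small $|t|$.

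\section{A competitor with two sheets}

The following proposition completes the proof of Theorem \ref{main}, since $2C_t$ contains $2P^1+P^2+P^3_t$.

\begin{pro}
For $t\ne0$ the cone $2P^1+P^2+P^3_t$ is not minimizing.
\end{pro}

\begin{proof}
Let $\Gamma=\{zw^2=3w-2\}\subset\C^2$. This is a smooth connected curve, the graph of $z=(3w-2)/w^2$. At $(1,1)$ it is tangent to the line $z=w$.

\textbf{Step 1: a local gain.} The point $(0,1,1,0)\in B_2$ lies on both $\R\times\Gamma$ and $P^3_t$. With $v=a_2+is$, the tangent cone of their sum at this point is $\R e\times(L_1+L_2)$. Here $L_1=\{y=0\}$ and $L_2=\{v=t\bar y\}$ are 2-planes in $(v,y)$-space, oriented by $v$ and by $y$.

The orthogonal complex structures for which $L_1$ is a positive complex line are $(v,y)\mapsto(iv,\pm iy)$. The first does not preserve $L_2$, and the second gives it the opposite orientation. By Theorem \ref{morgan} the tangent cone is not minimizing. So a modification of $\R\times\Gamma+P^3_t$ inside $B_2$ saves some area $\gamma>0$. We shall join $\R\times\Gamma$ to $2P^1+P^2$ at a cost less than $\gamma$.

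\textbf{Step 2: shrinking the cubic slowly.} For $\zeta=(z,w)\in\Gamma$, the component of $\zeta$ normal to $\Gamma$ satisfies
\begin{equation}\label{perp}
|\zeta^\perp|^2=\frac{36|w-1|^2}{|w|^4+|3-4/w|^2}\le\frac K{|\zeta|}\le K.
\end{equation}
Let $\kappa>0$ be small and $L$ large. Choose a smooth $\sigma:[0,\infty)\to[0,3]$ with $\sigma=0$ on $[0,2]$, $\sigma\le\kappa$ on $[0,L]$, $\sigma\ge\kappa$ on $[4,\infty)$, and $\sigma=3$ on $[2L,\infty)$. Define $\lambda$ by $\lambda(0)=1$ and $r\lambda'=-\sigma\lambda$. Then $\lambda(r)\le(4/r)^\kappa$. Writing $x=(s,Z)\in\R\times\C^2$, the map $\Theta(x)=(s,Z/\lambda(|x|))$ is a diffeomorphism. Let $V=\Theta^{-1}(\R\times\Gamma)$, which agrees with $\R\times\Gamma$ in $B_2$.

At a point $x=(s,\lambda\zeta)$ of $V$, the component of a unit tangent vector normal to $\R\times T_\zeta\Gamma$ has length at most $|\zeta^\perp||\lambda'|\le K(\kappa+1/L)$. The orientations of the two planes match in $B_2$, hence everywhere by connectedness. As $\phi_1$ is maximal at $\R\times T_\zeta\Gamma$, \eqref{perp} gives
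$$1-\phi_1(\vec V)\le K|\zeta^\perp|^2\lambda'^2\le K\frac{\lambda^3\sigma^2}{|Z||x|^2}.$$
On the shell $A=\{r\le|x|\le2r\}$, the differential of $x\mapsto(s,\lambda(r)Z/\lambda(|x|))$ and its inverse are bounded by an absolute constant. This map sends $V\cap A$ into $\R\times\lambda(r)\Gamma$, and $\H^2(\Gamma\cap B_\rho)\le3\pi\rho^2$ for all $\rho$. So $\H^3(V\cap A)\le Kr^3$ and $\int_{V\cap A}|Z|^{-1}\le Kr^2$. Summing over dyadic shells,
$$D_{\phi_1}(V)\le K\kappa^2\sum_{l\ge0}2^{-3\kappa l}+K\sum_{2^l\ge L/2}2^{-3\kappa l}\le K\kappa+K\kappa^{-1}L^{-3\kappa}.$$
Fix $\kappa$, and then $L$, so that $D_{\phi_1}(V)<\gamma/2$.

\textbf{Step 3: closing up.} The Lipschitz map
$$\Pi(s,z,w)=\Big(s,\ (|z|-|w|)_+\frac z{|z|},\ (|w|-|z|)_+\frac w{|w|}\Big)$$
retracts $\R\times\C^2$ onto $P^1\cup P^2$. Since $\min(|z|,|w|)$ is bounded on $\Gamma$, it moves $x\in V$ by at most $K\lambda(|x|)=O(|x|^{-3})$. By the constancy theorem $\Pi_\#V=k_1P^1+k_2P^2$. The integers $k_j$ are the degrees of the two ends of $\Gamma$ over the axes, so $k_1=2$ and $k_2=1$.

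The linear homotopy from the identity to $\Pi$ gives a current with boundary $2P^1+P^2-V$, whose mass in $B_{2R}\bs B_R$ stays bounded as $R\to\infty$. Slicing it, we find $\rho>2$ and an integral current $E$ with $\M(E)<\gamma/4$, such that $V\res B_\rho+E$ has the same boundary as $(2P^1+P^2)\res B_\rho$. Evaluating $\phi_1$ on both,
$$\M(V\res B_\rho)+\M(E)\le\M\big((2P^1+P^2)\res B_\rho\big)+D_{\phi_1}(V)+2\M(E).$$
The excess is less than $\gamma$. Adding $P^3_t\res B_\rho$ and making the modification of Step 1, we get a competitor of smaller mass.
\end{proof}

\section{Perturbations of a complex cone}

Let $X\subset\C^N$ be an algebraic cone of complex dimension two, such that $X^*=X\bs\{0\}$ is smooth and connected. Its normal bundle $\N$ has fibers $\C^N/T_xX$, which are constant along complex lines through $0$. So it makes sense to say that a section $F$ of $\Sym^j\N$ has \emph{degree} $p$, that is, $F(\tau x)=\tau^pF(x)$ for $\tau\in\C^*$. We consider the condition
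\begin{equation}\label{rigid}
\text{for $1\le j\le k$, every holomorphic section of $\Sym^j\N$ of degree $\le-j$ is zero.}
\end{equation}

Let $q$ be a complex symmetric bilinear form on $\C^N$ that vanishes on each $T_xX$, $x\in X^*$. Let $g$ be the Euclidean scalar product, and for small real $t$ set $g_t=g+t\re q$. All the $g_t$ induce the same metric on $X^*$, for which linear functions are harmonic. So $X^*$ is minimal for each $g_t$.

\begin{pro}\label{open}
If \eqref{rigid} holds, then $kX$ is minimizing for $g_t$ when $|t|$ is small.
\end{pro}

Suppose this fails for a sequence $t_\nu\to0$, and apply Section \ref{stop} with $C_\nu=C=kX$. Write $\alpha=\omega^2/2$, $D=D_\alpha$ and $H(T)=\int\delta^2\,d\|T\|$. Let $\pi$ be the nearest point projection onto $X$, defined on a cone $\{\delta<\delta_0\}$. Let $Y$ be a map, smooth off $0$ and positively homogeneous of degree one, which equals $x-\pi(x)$ on that cone.

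\begin{lem}\label{error}
For large $\nu$, the cycle $T=T_\nu$ satisfies $D(T)\le K|t_\nu|H(T)$, and
\begin{equation}\label{mean}
\delta(x)^2\le K|x|^{-4}\int_{|x'-x|\le|x|/2}\delta^2\,d\|T\|\quad\text{for }x\in\spt T\bs\{0\}.
\end{equation}
\end{lem}

\begin{proof}
Write $t=t_\nu$. On $\{\delta<\delta_0\}$ let $E(x,\xi)$ be $\delta(x)^2$ plus the squared distance between the unoriented planes $\xi$ and $T_{\pi(x)}X$. Elsewhere let $E=1$.

Let $f$ be homogeneous of degree two, smooth off $0$, comparable to $\dist(\cdot,X)^2$, and equal near $X^*$ to $\rho^2/2$, where $\rho$ is the $g_t$-distance to $X$. Near $X^*$ its $g_t$-Hessian is the identity on the normal space at the nearest point. On the tangent space it has eigenvalues $-\kappa_a\rho/(1-\kappa_a\rho)$, where the principal curvatures $\kappa_a$ have sum zero. So its trace on any plane $\xi$ satisfies
$$\Delta_\xi f\ge cE-K\delta^2,$$
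and this is trivially true where $\delta$ is bounded below. The first variation of $T$ is zero for vector fields that vanish on $X$, because their flows fix the prescribed boundary. The field $\nabla f$, cut off near $0$, gives $\int E\,d\|T\|\le KH(T)$. The fields $\varphi\nabla f-f\nabla\varphi$ show that $\Delta f\ge-Kf/|x|^2$ weakly on $T$ off the origin, including across $\partial B$. The mean value inequality \cite[\S3]{MS} gives \eqref{mean}.

Next let $\beta=d(\im q(Y,dx))$ and $\psi=\beta\wedge\omega$, so that
$$\beta(v,v')=\im\big[q(DYv,v')-q(DYv',v)\big].$$
For unit simple $\xi$ set $G(x,\xi)=|\xi|_{g_t}-1-t\psi_x(\xi)$. Since $DY_x$ preserves $T_{\pi(x)}X$, on which $q$ vanishes, we have $G(x,T_{\pi(x)}X)=0$.

Now let $x\in X^*$, and let $\xi$ be the graph of a small real linear map $p$ from $T_xX$ to its orthogonal complement. Take a unitary basis $f_1,f_2$ of $T_xX$. To first order in $p$,
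$$\psi_x(\xi)=\sum_a\im\big[q(pf_a,if_a)-q(p(if_a),f_a)\big]=\sum_a\re\big[q(pf_a,f_a)+q(p(if_a),if_a)\big].$$
This is also the first order term of $(|\xi|_{g_t}-1)/t$. So $G$ and its differential vanish at $(x,T_xX)$. By homogeneity,
$$|G|\le K|t|\,(E+1-\alpha(\xi)),$$
where $1-\alpha(\xi)$ takes care of planes with the reversed orientation.

The form $\psi$ has a Lipschitz primitive which vanishes on $X$, so $T(\psi)=0$. In $B_2$ the $g_t$-mass of $T$ is less than $\M(kX\res B_2)=\M(T\res B_2)-D(T)$. Therefore $D(T)\le-\int G\,d\|T\|\le K|t|(H(T)+D(T))$, and the lemma follows.
\end{proof}

Call a cycle \emph{admissible} if it satisfies \eqref{mass} and \eqref{mean} with the constants found above. This class is preserved by dilations, and by limits in which the mass measures converge. Say that $T$ is \emph{$\e$-near $kX$ outside $B_r$} if $\delta\le\e$ on $\spt T\bs\overline B_r$, and the image under $\pi$ of this part of $T$ is $kX$ outside $\overline B_r$. Set
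$$A_l=\{2^l\le|x|<2^{l+1}\},\qquad h_l=\int_{A_l}\delta^2\,d\|T\|,\qquad d_l=D(T,A_l).$$
The next lemma replaces the harmonic extension estimates of \cite{Li2}. It is the place where the number of sheets matters.

\begin{lem}\label{local}
For every $\eta>0$ there are $\e>0$ and an integer $L$ such that every admissible $T$ which is $\e$-near $kX$ outside $B_{1/16}$ satisfies
$$h_0\le\eta\sum_{l\ge-3}\frac{h_l}{1+l^2}+L\sum_{l=-3}^Ld_l.$$
\end{lem}

\begin{proof}
Otherwise there are counterexamples $T^n$ with $\e=1/n$ and $L=n$. Let $\lambda_n^2=h_0(T^n)$, so that $0<\lambda_n\to0$. For each $l\ge-3$ we have $h_l\le\eta^{-1}(1+l^2)\lambda_n^2$ and $d_l=o(\lambda_n^2)$. We work in $\Omega=\{|x|>1/4\}$. By \eqref{mean},
\begin{equation}\label{height}
|Y(x)|\le K\lambda_n|x|^{-1}\log(8|x|)\quad\text{on }\spt T^n\cap\Omega.
\end{equation}
The homotopy formula gives $T^n\to kX$ in $\Omega$. Since $d_l\to0$, the mass measures converge too. Hence $\int|\vec T^n-\vec X\circ\pi|^2\,d\|T^n\|\to0$ on compact subsets of $\Omega$.

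For $1\le j\le k$, consider the measures $\pi_\#\big((Y/\lambda_n)^j\|T^n\|\big)$, with values in $\Sym^j\N$. Along a subsequence they converge in $\Omega$ to $F_j\,\H^4\res X$, where
\begin{equation}\label{growth}
|F_j(x)|\le K\big(|x|^{-1}\log(8|x|)\big)^j.
\end{equation}

\textbf{The $F_j$ are holomorphic.} Take a holomorphic chart $(u,y):O\to\Delta\times\Delta'\subset\C^2\times\C^{N-2}$, defined near the compact set $\overline O\subset\Omega$, in which $X=\{y=0\}$. For large $n$ and almost every $u\in\Delta$, the slice of $T^n\res O$ over $u$ is a finite sum $\sum\theta_a[y_a]$, with integers $\theta_a$ of sum $k$ and $|y_a|\le K\lambda_n$. For a complex linear form $\ell$ in $y$ set
$$F^n(u)=\lambda_n^{-j}\sum_a\theta_a\,\ell(y_a)^j.$$
These functions are bounded in $L^1(\Delta)$. On the support of $T^n$ we have $y=dy_{\pi(x)}(Y)+O(\lambda_n^2)$. Together with the convergence of the tangent planes, this shows that $F^n$ converges weakly to $\langle(d\ell)^j,F_j\rangle$.

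Let $\vartheta$ be a test form of type $(2,1)$ on $\Delta$. The form $d(\ell^j)\wedge u^*\vartheta$ has type $(3,1)$, so it vanishes on complex planes. By Stokes' theorem and Lemma \ref{wirt},
$$\Big|\int F^n\,\bar\partial\vartheta\Big|=\lambda_n^{-j}\big|(T^n\res O)(d(\ell^j)\wedge u^*\vartheta)\big|\le K\|\vartheta\|_\infty\,\lambda_n^{-1}D(T^n,O)^{1/2}.$$
So $\bar\partial F^n$ is a measure whose total variation tends to zero. As $\ell$ is arbitrary, $F_j$ is holomorphic. Moreover the convergence of $F^n$ holds in $L^1_{loc}$. Indeed, for a cut-off function $\chi$, the Bochner--Martinelli formula writes $\chi F^n$ as the convolution of a locally integrable kernel with the bounded measures $\bar\partial(\chi F^n)$, so $\chi F^n$ is precompact in $L^1$.

\textbf{The $F_j$ vanish.} Expand $\tau\mapsto F_j(\tau x)$ in a Laurent series. The coefficient of $\tau^p$ is a holomorphic section of degree $p$. It is zero for $p>-j$ by \eqref{growth}, and for $p\le-j$ by \eqref{rigid}. So $F^n\to0$ in $L^1_{loc}$, for all $\ell$ and $1\le j\le k$.

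\textbf{The sheets collapse.} For a small $c>0$, the part of $T^n\res O$ where the oriented Jacobian of $u$ is less than $c$ has mass tending to zero. Negative multiplicities come from this part, so $\int\sum\theta_a^-\,du\to0$. Where some $\theta_a$ is negative we have $\sum|\theta_a|\le(k+2)\sum\theta_a^-$, so the total mass of such slices tends to zero.

Every other slice consists of $k$ points, counted with multiplicity. For each coordinate of $y/\lambda_n$, the first $k$ power sums of these points tend to zero in measure. By Newton's identities the points $y_a/\lambda_n$ themselves tend to zero in measure. Since $|y|/\lambda_n$ is bounded, the area formula gives $\lambda_n^{-2}\int|y|^2\,d\|T^n\|\to0$ locally in $O$. Covering $X\cap\overline A_0$ by finitely many charts, we get $h_0(T^n)=o(\lambda_n^2)$, which is absurd.
\end{proof}

\begin{lem}[uniqueness]\label{unique}
Let $S$ be admissible and $\e$-near $kX$ outside some ball, with $\e<\delta_0$. If $D(S)=0$ and $H(S)<\infty$, then $\spt S\subset X$.
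\end{lem}

\begin{proof}
By \eqref{mean}, $\delta\to0$ at infinity on $\spt S$. So for each $\eta$, Lemma \ref{local} applies at all large scales. Since $\sum_{l\in\mathbb Z}(1+l^2)^{-1}<4$, the finite numbers $b_l=\sup_{j\ge l}h_j$ satisfy $b_l\le4\eta\,b_{l-3}$ for large $l$. Thus $b_l$ decays faster than any geometric sequence. By \eqref{mean}, $\dist(x,X)$ decays on $\spt S$ faster than any power of $|x|$.

Every polynomial that vanishes on $X$ therefore tends to zero at infinity on $\spt S$. This set is a complex surface by Theorem \ref{king}, so the polynomial vanishes on it by the maximum principle.
\end{proof}

\begin{proof}[Proof of Proposition \ref{open}]
Take $\e<\delta_0$ and $L$ from Lemma \ref{local} with $\eta=1/8$, and use this $\e$ to define $r_\nu$. Let $r\ge r_\nu$, $r>0$. By the constancy theorem $T_\nu$ is $\e$-near $kX$ outside $B_r$. Apply Lemma \ref{local} at the scales $2^lr$, $l\ge4$, sum, and use \eqref{mass} in $B_{16r}$. This gives
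$$H(T_\nu)\le Kr^4+\tfrac12H(T_\nu)+KD(T_\nu).$$
Here $H(T_\nu)$ is finite. By Lemma \ref{error}, for large $\nu$,
$$H(T_\nu)\le Kr_\nu^4,\qquad D(T_\nu)\le K|t_\nu|r_\nu^4.$$
If $r_\nu=0$, then $T_\nu$ is supported in $X$ and equals $kX$, although it saves area. So $r_\nu>0$, and Lemma \ref{limit} gives a limit $S$ with $D(S)=0$, $H(S)\le K$ and $\spt S\not\subset X$. This contradicts Lemma \ref{unique}.
\end{proof}

We also need a criterion in the opposite direction.

\begin{pro}\label{unstable}
Let $\iota:\widehat X\to X^*$ be a covering of degree $k$. Let $u$ be a holomorphic section of $\iota^*\N$, homogeneous of degree $-1$ under positive dilations. Suppose that $q(u,\iota)\equiv0$, and that $q(u,W)\ne0$ for some tangent vector $W$. Then $kX$ is not minimizing for $g_t$ when $t\ne0$ is small.
\end{pro}

\begin{proof}
Let $b=b_\xi$ be the restriction of $\re q$ to the plane $\xi$. From $|\xi|_{g_t}=\det(I+tb)^{1/2}$ we get
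$$\tfrac12\big(|\xi|_{g_t}+|\xi|_{g_{-t}}\big)=1+\tfrac{t^2}8(\tr b)^2-\tfrac{t^2}4|b|^2+O(t^4|b|^4).$$
Since $\tr b=0$ on complex planes, Lemma \ref{wirt} gives $(\tr b)^2\le K(1-\alpha(\xi))$. So for small $t$, if $T$ is a compactly supported modification of $kX$, the average of its mass excesses for $g_t$ and $g_{-t}$ is at most
\begin{equation}\label{excess}
2D(T)-\frac{t^2}8\int|b|^2\,d\|T\|.
\end{equation}
Multiplication by $i$ preserves $X$ and exchanges $g_t$ and $g_{-t}$. It is therefore enough to make \eqref{excess} negative.

Represent $u$ by vectors orthogonal to $X$. For $\chi\in C_c^\infty(\R)$ let $v=\chi(\log|\iota|)\,u$, and let $T$ be the image of $\widehat X$ under $\iota+\sigma v$, with $\sigma$ small. As $u$ is holomorphic, the normal part of $du$ is complex linear. So the tangent planes of $T$ are within $K|\sigma\chi'||\iota|^{-2}+O(\sigma^2)$ of complex planes, and
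$$D(T)\le K\sigma^2\int_\R\chi'^2+O(|\sigma|^3).$$
Along the radial field we have $dv(\iota)=(\chi'-\chi)u$. Differentiating $q(\iota,v)=0$ gives $q(\iota,dv(W))=-\chi\,q(u,W)$. So on the images of the radial field and of a tangent vector $W$, the form $q$ takes the value $\sigma(\chi'-2\chi)q(u,W)+O(\sigma^2)$. Using both $W$ and $iW$, we get
$$\int|b|^2\,d\|T\|\ge c\sigma^2\int_\R(\chi'-2\chi)^2-O(|\sigma|^3)\ge4c\sigma^2\int_\R\chi^2-O(|\sigma|^3).$$
The constants $K,c$ do not depend on $\chi$. Choose $\chi$ with $\int\chi'^2/\int\chi^2$ much smaller than $t^2$, and then $\sigma$ small.
\end{proof}

\section{An explicit cone, and conclusion}

Fix $Q\ge1$, and set $M=2Q+2$ and $d=12M$. In $\C^4\bs\{0\}$ let $\widetilde X=\{f_1=f_2=0\}$, where
$$f_1=\zeta_3^{2d}-\zeta_1^{2d}-\zeta_2^{2d},\qquad f_2=\zeta_4^{2d}-\zeta_1^{2d}+\zeta_2^{2d}.$$
At a point of $\widetilde X$ at most one coordinate vanishes, so $df_1$ and $df_2$ are independent there. Thus $\widetilde X$ is the cone over a smooth complete intersection curve, which is connected. Let
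$$\mathcal A=\big\{\alpha\in\{0,\dots,6M-1\}^4:\ |\alpha|=d,\ \alpha_1+\alpha_2\equiv1\bmod M\big\},$$
and define $\Phi:\C^4\to\C^N=\C^{\mathcal A}$ by $x_\alpha=\zeta^\alpha$. This map is invariant under the finite group
$$G=\{\tau\operatorname{diag}(\varepsilon,\varepsilon,1,1):\ \varepsilon^M=1,\ \tau^d\varepsilon=1\}.$$
An element of $G$ multiplies $f_1$ and $f_2$ by $\tau^{2d}=\varepsilon^{-2}$. This defines a character $\varrho$ of $G$, of order $Q+1$. The group $G$ preserves $\widetilde X$ and acts freely on it.

\begin{lem}
The map $\Phi$ is an immersion near $\widetilde X$, and it embeds $\widetilde X/G$.
\end{lem}

\begin{proof}
The symmetries $\zeta_1\leftrightarrow\zeta_2$ and $\zeta_3\leftrightarrow\zeta_4$ preserve $\mathcal A$ and $G$. So it is enough to study $\Phi$ on the sets $\{\zeta^\alpha\ne0\}$ for
$$\alpha=(4M+1,4M,4M-1,0)\quad\text{and}\quad\alpha=(4M+1,0,4M,4M-1).$$
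In both cases $\zeta^\alpha$ and its products with $\zeta_2/\zeta_1$, $\zeta_4/\zeta_3$ and $(\zeta_1/\zeta_3)^M$ are components of $\Phi$. These four functions are local coordinates, and they determine $\zeta$ up to $G$. Finally $\Phi$ is homogeneous and has no zero on $\widetilde X$, so it is proper from $\widetilde X$ to $\C^N\bs\{0\}$.
\end{proof}

So $X=\Phi(\widetilde X)\cup\{0\}$ is an algebraic cone with smooth connected link. We pull $\N$ back to $\widetilde X$. The image of $D\Phi$ defines a subbundle $\N'\subset\N$ of rank two. It is trivialized by the two functionals $D\Phi(v)\mapsto df_a(v)$, which have degree $d$ in $\zeta$ and are multiplied by $\varrho$ under $G$.

\begin{lem}
The cone $X$ satisfies \eqref{rigid} with $k=Q$.
\end{lem}

\begin{proof}
For each family $c=(c_\alpha)$ with $\sum c_\alpha\alpha=0$, the covector
$$n_c=\sum_\alpha c_\alpha(\zeta_1\zeta_2\zeta_3\zeta_4)^{6M-1}\zeta^{-\alpha}\,dx_\alpha$$
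is polynomial in $\zeta$, of degree $d-4$. These covectors annihilate the image of $D\Phi$, and they span its annihilator wherever all $\zeta_a\ne0$.

Let $F\ne0$ be a holomorphic section of $\Sym^j\N$ of degree $p\le-j$, with $1\le j\le Q$. On $\widetilde X$ it is $G$-invariant and has degree $pd$. Let $r\ge0$ be the largest integer such that some contraction $F'$ of $F$ with $r$ covectors $n_c$ is not identically zero. Then $F'$ takes values in $\Sym^{j-r}\N'$, on a dense set and hence everywhere. Its components in the above trivialization are holomorphic functions on $\widetilde X$ of degree
$$pd+r(d-4)+(j-r)d=(p+j)d-4r\le0.$$
A nonzero function of this kind has degree zero and is constant. So $r=0$, and the components of $F$ are constants. But $G$ multiplies them by $\varrho^j$, which is a nontrivial character. Hence $F=0$, a contradiction.
\end{proof}

Let $\beta=(2M+1,2M,3M,3M-1)$. For $a<b$ the monomial $\zeta^\beta\zeta_a^M\zeta_b^M$ is a component of $\Phi$, which we call $x_{ab}$. Let $q$ be the bilinear form associated to
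$$x_{13}x_{24}+x_{14}x_{23}-2x_{12}x_{34}.$$
Then $q(\Phi,\Phi)=0$ on $\C^4$. With $l_a=d\zeta_a/\zeta_a$, a direct expansion gives
\begin{equation}\label{quadric}
q(d\Phi,d\Phi)=\frac{M^2}2\,x_{12}x_{34}\big[(2l_3-l_1-l_2)(2l_4-l_1-l_2)-(l_1-l_2)^2\big].
\end{equation}
On $\widetilde X$, with $A=(\zeta_3/\zeta_4)^{2d}$, the equations $df_1=df_2=0$ read
$$2l_3-l_1-l_2=A^{-1}(l_1-l_2),\qquad2l_4-l_1-l_2=A(l_1-l_2).$$
So $q$ vanishes on the tangent spaces of $X$. By Proposition \ref{open}, the cones $X,2X,\dots,QX$ are minimizing for $g_t$ when $|t|$ is small.

Now let $u$ be the section of $\N'$ with components $(1,0)$. It descends to $\widehat X=\widetilde X/\ker\varrho$, a covering of $X^*$ of degree $Q+1$, and it has degree $-1$ there. Differentiating $q(\Phi,\Phi)=0$ gives $q(u,\Phi)=0$. At a point where all $\zeta_a\ne0$, the section $u$ is a nonzero multiple of $D\Phi(\partial/\partial\zeta_3)$. For $W$ tangent to $\widetilde X$, \eqref{quadric} then shows that $q(u,D\Phi W)$ is a nonzero multiple of $(2l_4-l_1-l_2)(W)=A(l_1-l_2)(W)$. This is not always zero, because $(\zeta_1,\zeta_2)$ are local coordinates on $\widetilde X$.

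By Proposition \ref{unstable}, $(Q+1)X$ is not minimizing for $g_t$ when $t\ne0$ is small, and so no larger multiple is. Fix such a $t$. The image of $X$ under a linear isometry from $(\C^N,g_t)$ onto $\R^{2N}$ is the cone required in Theorem \ref{second}.\qed

\section{A corollary and further questions}

\begin{cor}
All minimizing cones of dimension $m\ge1$ are calibrated if and only if $m\le2$. For $m\ge3$ and $n\ge m+4$ there is a minimizing sum of three $m$-planes in $\R^n$ whose double is not minimizing.
\end{cor}

\begin{proof}
A minimizing cone of dimension one is a multiple of a line. In dimension two, Theorem \ref{morgan} provides a K\"ahler form as a calibration. For $m\ge3$, take $\R^{m-3}\times C_t\subset\R^{m+4}\subset\R^n$ with $0<|t|<t_0$.
\end{proof}

\begin{rem}
Two questions remain. Is every minimizing cone of codimension two or three calibrated? And is there a minimizing cone of dimension three, with smooth connected link, that is not calibrated? Our constructions do not reach these cases.
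\end{rem}

\end{document}
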